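\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\refthm}[1]{Theorem~\ref{Thm:#1}}
\newcommand{\reflem}[1]{Lemma~\ref{Lem:#1}}
\newcommand{\refprop}[1]{Proposition~\ref{Prop:#1}}
\newcommand{\refcor}[1]{Corollary~\ref{Cor:#1}}
\newcommand{\refsec}[1]{Section~\ref{Sec:#1}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bdy}{\partial}

\title{Uniqueness of closed braids obtained by twisting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Malyutin and Netsvetaev showed that a sufficiently twisted braid on $n$ strands is, up to conjugacy, the only $n$-braid representing its closure. Their argument does not say how much twisting is needed. In this paper, we find the exact amount for every $n\geq 3$. Uniqueness holds when the fractional Dehn twist coefficient exceeds $n-1$ in absolute value, and it can fail when the coefficient equals $n-1$. No positivity or hyperbolicity is assumed. For $n\geq 4$, we show that the closure of such a braid also has a unique $n$-bridge sphere and a unique $n$-strand braid axis.
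\end{abstract}

\maketitle

\section{Introduction}

Every oriented link in the 3-sphere is the closure of a braid, by a theorem of Alexander from the 1920s~\cite{Alexander}. Conjugate braids have isotopic closures, and Garside solved the conjugacy problem for braids in the 1960s~\cite{Garside}. However, conjugacy does not classify links, even when the number of strands is as small as possible. Murasugi and Thomas gave counterexamples in the 1970s~\cite{MurasugiThomas}, and a single knot can have infinitely many conjugacy classes of $n$-braid representatives; see for example~\cite{ShinjoStoimenow}. Birman and Menasco found all such coincidences on three strands~\cite{BM3}. For more strands, their Markov theorem without stabilization~\cite{MTWS} accounts for the coincidences by finitely many moves, but does not list the moves.

Our interest is in braids with many full twists. Twisting is measured by the fractional Dehn twist coefficient $\omega(\beta)$, or by the Dehornoy floor $[\beta]_D$; both are recalled in \refsec{Arcs}. Using the work of Birman and Menasco, Malyutin and Netsvetaev~\cite{MN} proved that there is an integer $r(n)$ such that, if $\beta$ is an $n$-braid with $[\beta]_D>r(n)$, then every $n$-braid with the same closure is conjugate to $\beta$. Here we follow the formulation of Ito~\cite{Ito}, and we take $r(n)$ to be the least such integer. Malyutin and Netsvetaev also showed that sufficiently twisted braids realise the braid index, and conjectured that $n$ full twists suffice. Feller and Hubbard~\cite{FellerHubbard} confirmed this for the braid index, proving that it equals $n$ when $|\omega(\beta)|>n-1$. Their proof uses a concordance invariant, and it does not give uniqueness.

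The value of $r(n)$ has remained open. As we recall them, Dehornoy's lectures~\cite{Dehornoy} report bounds for $n=3$ and $n=4$, and attribute to Ito the conjecture that $r(n)\leq n-1$. We know of no explicit bound in the literature that holds for all $n$. In this paper, we determine the threshold exactly.

\begin{theorem}\label{Thm:Main}
Let $n\geq 3$, and let $\beta$ be an $n$-braid with $|\omega(\beta)|>n-1$. Then every $n$-braid whose closure is isotopic to that of $\beta$ is conjugate to $\beta$.

The bound is sharp: for every $n\geq 3$ there are non-conjugate $n$-braids with isotopic closures and with $\omega=n-1$.
\end{theorem}

\begin{corollary}\label{Cor:Floor}
For every $n\geq 3$, we have $r(n)=n-1$.
\end{corollary}

Note that \refthm{Main} places no condition on the second braid. The braid $\beta$ may be periodic, reducible or pseudo-Anosov, and its closure may have any number of components. For such a braid, deciding whether another $n$-braid gives the same link is exactly the conjugacy problem. For $n\geq4$, we deduce the theorem from a geometric statement.

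\begin{theorem}\label{Thm:MainGeometric}
Let $n\geq 4$, and let $L$ be the closure of an $n$-braid $\beta$ with axis $A$, where $|\omega(\beta)|>n-1$. Then every $n$-bridge sphere for $L$ is isotopic, preserving $L$, to the union of two pages of the open book with binding $A$. Every axis about which $L$ is a closed $n$-braid is isotopic to $A$ in $S^3-L$.
\end{theorem}

Our argument resembles the approach of de~Paiva and Purcell to Lorenz links~\cite{dPP}. They regard a link with full twists as a Dehn filling of a parent link. To replace the ineffective bounds of Dehn filling by explicit ones, they use a theorem of Ito~\cite{Ito} to move an essential torus off the braid axis, and then count strands. We work with the parent link $L\cup A$, and with the bridge sphere formed by two pages of a second axis in place of the torus. Once $A$ lies on this sphere, a count of strands identifies the sphere.

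A bridge sphere is compressible, so Ito's theorem does not apply to it. In \refsec{Parent} we use instead Gabai's thin position~\cite{Gabai}, which Rieck applied to Heegaard surfaces of Dehn fillings~\cite{Rieck}. We compare the sweep-out with the pages in the manner of Rubinstein and Scharlemann~\cite{RS}, Bachman and Schleimer~\cite{BS}, and Cengiz~\cite{Cengiz}. The idea of bounding twisting by the singularities around a vertex comes from Ito~\cite{Ito} and from Ito and Kawamuro~\cite{IK}. The closest result proved by such methods is due to Johnson~\cite{Johnson}: an open book whose monodromy has large displacement in the arc and curve complex is the unique one of least complexity. That hypothesis cannot be achieved by adding boundary twists. Most of our work goes into obtaining the exact constant.

Uniqueness is proved in \refsec{Uniqueness}, along with consequences for symmetries, twist families and T-links. The examples are in \refsec{Examples}.

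\section{Results on arcs and twisting}\label{Sec:Arcs}

This section collects what we need about the fractional Dehn twist coefficient. Links are oriented. We write $\sigma_i$ for the standard generators of the braid group $B_n$, and $\Delta^2=(\sigma_1\dots\sigma_{n-1})^n$ for the full twist.

Let $D$ be a disc with $n\geq 3$ marked points, and let $F$ be the complement of the marked points. An \emph{arc} in $D$ is an embedded arc that runs from $\bdy D$ to another point of $\bdy D$ or to a marked point, and whose interior lies in the interior of $F$. It is \emph{inessential} if it cuts off a disc with no marked points, and \emph{essential} otherwise.

Give the interior of $F$ a complete hyperbolic metric of finite area. The boundary lines of the universal cover $\widetilde F$ and the lifts of the marked points correspond to the parabolic fixed points on the circle $\RR\cup\{\infty\}$. We call these \emph{cusps}. Fix a boundary line $\ell$, and normalise so that its cusp is $\infty$, with stabiliser generated by $x\mapsto x+1$. Identify $\ell$ with a copy of $\RR$ on which this generator also acts by adding $1$.

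\begin{definition}[Position]
Let $\gamma$ be an arc with an endpoint $v\in\bdy D$, and let $\tilde v\in\ell$ be a lift of $v$. If $\gamma$ is essential, its lift starting at $\tilde v$ ends at a cusp other than $\infty$. This real number is the \emph{position} $x(\gamma,\tilde v)$. If $\gamma$ is inessential, the lift ends on $\ell$. We then set $x(\gamma,\tilde v)=+\infty$ if it ends at a point greater than $\tilde v$, and $x(\gamma,\tilde v)=-\infty$ otherwise.
\end{definition}

The position depends only on the homotopy class of $\gamma$ relative to its endpoints, and $x(\gamma,\tilde v+1)=x(\gamma,\tilde v)+1$. The orientation of $\ell$ gives $\gamma$ a positive and a negative side at $v$.

\begin{lemma}\label{Lem:Order}
Let $\gamma$ and $\gamma'$ be arcs.
\begin{enumerate}
\item If both are essential, and they have lifts with disjoint interiors starting at points $\tilde v<\tilde w$ of $\ell$, then $x(\gamma,\tilde v)\leq x(\gamma',\tilde w)$.
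\item Suppose both start at $v$, their interiors are disjoint, and $\gamma'$ leaves $v$ on the positive side of $\gamma$. Then $x(\gamma,\tilde v)\leq x(\gamma',\tilde v)$. If both are essential, then also $x(\gamma',\tilde v)\leq x(\gamma,\tilde v)+1$.
\item Suppose both are essential and start at $v$. Suppose each has interior disjoint from an essential arc $\eta$ that starts at a point $w\neq v$. Then $|x(\gamma,\tilde v)-x(\gamma',\tilde v)|\leq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lift of $\gamma$ at $\tilde v$ separates $\widetilde F$. In (1) and (2), the lift of $\gamma'$ lies on its positive side. This gives (1) and the first inequality of (2). The second follows from (1), applied to $\gamma'$ at $\tilde v$ and $\gamma$ at $\tilde v+1$. For (3), choose $\tilde w$ with $\tilde w<\tilde v<\tilde w+1$. By (1), both positions lie between $x(\eta,\tilde w)$ and $x(\eta,\tilde w)+1$.
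\end{proof}

A braid $\beta$ is a mapping class of $F$ fixing $\bdy D$ pointwise. Its lift fixing $\ell$ pointwise induces an increasing homeomorphism of $\RR$ that commutes with $x\mapsto x+1$. We denote this homeomorphism by $\beta$ too, and choose signs so that $\Delta^2(x)=x+1$. Then $\sigma_i(x)\geq x$ for all $i$ and $x$; see Short and Wiest~\cite{ShortWiest}. The \emph{fractional Dehn twist coefficient} is the translation number
\[ \omega(\beta)=\lim_{j\to\infty}\frac{\beta^j(x)-x}{j}; \]
see Malyutin~\cite{Malyutin}, or~\cite{IK}. It is a conjugacy invariant, it changes sign under inversion and under taking the mirror image, and $\omega(\Delta^{2m}\beta)=\omega(\beta)+m$. We will often use the following consequence of the definition. For an integer $R$,
\begin{equation}\label{Eqn:Translation}
\beta(x)\leq x+R \mbox{ for some } x\in\RR \quad\Longrightarrow\quad \omega(\beta)\leq R,
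\end{equation}
and the same holds with both inequalities reversed.

Let $\prec$ be Dehornoy's order on $B_n$. As in~\cite{Ito}, the \emph{Dehornoy floor} $[\beta]_D$ is the least integer $m\geq 0$ with $\Delta^{-2m-2}\prec\beta\prec\Delta^{2m+2}$. By~\cite[Lemma~7.4]{Malyutin},
\begin{equation}\label{Eqn:Floor}
[\beta]_D\leq|\omega(\beta)|\leq[\beta]_D+1.
\end{equation}

\subsection{Closed braids}

Let $L$ be the closure of $\beta\in B_n$, with axis $A$ oriented to have linking number $n$ with $L$. There is a fibration $\theta\colon S^3-A\to\RR/2\pi\ZZ$ whose \emph{pages} $D_t=A\cup\theta^{-1}(t)$ are discs meeting $L$ positively in $n$ points. We regard these points as marked. Two $n$-braids are conjugate if and only if an isotopy of $S^3$ carries the closure and oriented axis of one to those of the other; see Morton~\cite{Morton}. So the parent link $L\cup A$ records precisely the conjugacy class of $\beta$.

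An \emph{$n$-bridge sphere} for $L$ is a sphere that cuts $(S^3,L)$ into two trivial tangles of $n$ strands each. The sphere $D_0\cup D_\pi$ is an example.

For three strands we use the following part of the classification theorem of Birman and Menasco.

\begin{theorem}[Birman and Menasco~\cite{BM3}]\label{Thm:BM}
If a link is represented by more than one conjugacy class in $B_3$, then each of these classes contains a braid $\sigma_1^a\sigma_2^b\sigma_1^c\sigma_2^d$ with $a,b,c,d\in\ZZ$. \qed
\end{theorem}

\begin{corollary}\label{Cor:Three}
If $\beta\in B_3$ and $|\omega(\beta)|>2$, then every $3$-braid with the same closure is conjugate to $\beta$.
\end{corollary}

\begin{proof}
Each generator fixes an essential arc. So there are $y\leq z\leq y+1$ with $\sigma_1(y)=y$ and $\sigma_2(z)=z$. Then $\sigma_1^a\sigma_2^b(y)\leq\sigma_1^a(z)\leq y+1$, and similarly $\sigma_1^a\sigma_2^b(y)\geq\sigma_1^a(z-1)\geq y-1$. Hence the braids of \refthm{BM} move $y$ by at most $2$, and they have $|\omega|\leq 2$ by \eqref{Eqn:Translation}.
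\end{proof}

\section{Bridge spheres and the parent link}\label{Sec:Parent}

In this section, we show that twisting forces the axis onto every $n$-bridge sphere. Let $n\geq 4$, let $L$ be the closure of $\beta\in B_n$ with axis $A$, and let $\Sigma$ be an $n$-bridge sphere for $L$. Until \refthm{Bridge}, we assume that
\begin{center}
\emph{$A$ is not isotopic in $S^3-L$ to a curve on $\Sigma$.}
\end{center}
Our aim is to prove that $|\omega(\beta)|\leq n-1$.

\subsection{Thin position}

Remove a one-dimensional spine from each of the two trivial tangles. What remains is a product $\Sigma\times(-1,1)$ in which $L$ is vertical. Let $f$ be the projection to $(-1,1)$, and let $\Sigma_s=f^{-1}(s)$. Isotope $A$ in $S^3-L$, carrying the pages along, so that $A$ lies in this product and $f|_A$ is a Morse function with distinct critical values. For each interval between consecutive critical values, record the number $|A\cap\Sigma_s|$, and list these numbers in non-increasing order. Choose the position of $A$ so that the list is lexicographically least.

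Fix an open interval $I$ between consecutive critical values, with a minimum of $A$ at its lower end and a maximum at its upper end. For $s\in I$, the axis meets $\Sigma_s$ in $2k$ points, where $k\geq 1$. We call these the \emph{vertices}. They cut $A$ into \emph{upper} and \emph{lower} segments, which alternate.

\begin{definition}[States]
Let $s\in I$. Suppose that $D_t$ is transverse to $\Sigma_s$ and that $D_t\cap\Sigma_s$ misses $L$. The \emph{state} at $(s,t)$ is the collection of the $k$ arc components of $D_t\cap\Sigma_s$, viewed up to isotopy in the marked disc $D_t$. Circle components are ignored.

A state is \emph{high} if one of its arcs and an upper segment of $A$ together bound a disc in $D_t$ with no marked points. It is \emph{low} if the same holds with a lower segment. The level $s$ is high (or low) if some state at that level is high (or low).
\end{definition}

By passing to an outermost arc, we see that a state with an inessential arc is high or low. States are locally constant in $(s,t)$, so the high levels and the low levels form open sets. Levels near the top of $I$ are high, as one sees in a page that points downwards at the maximum of $A$. Similarly, levels near the bottom of $I$ are low.

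\begin{lemma}\label{Lem:Thin}
No level in $I$ is both high and low.
\end{lemma}

\begin{proof}
Suppose $s$ is both. Then there are discs $E_+$ and $E_-$ in pages, disjoint from $L$, with $\bdy E_\pm=\alpha_\pm\cup\delta_\pm$. Here $\alpha_\pm\subset\Sigma_s$, while $\delta_+$ is an upper segment and $\delta_-$ is a lower segment. Since states are locally constant, we may take the two pages to be distinct. Then $E_+$ and $E_-$ meet only in common endpoints of $\delta_+$ and $\delta_-$. Isotope $A$ across both discs, replacing $\delta_\pm$ by $\alpha_\pm$.

If $\delta_+$ and $\delta_-$ share both endpoints, the new curve lies on $\Sigma_s$, contrary to our assumption. If they share one endpoint, tilt $\alpha_+\cup\alpha_-$ to make it monotone. If they share none, perturb $\alpha_+$ to have one maximum just below $s$, and $\alpha_-$ to have one minimum just above $s$. In the last two cases, the new curve meets every regular level in $I$ in fewer than $2k$ points. Outside $I$, it is a subset of the old curve, with no new critical points. So an entry $2k$ of the list is replaced by smaller entries, and the other entries are kept, lowered or deleted. This contradicts minimality.
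\end{proof}

Choose $a<b$ in $I$ with $a$ low and $b$ high. The \emph{special points} of $\Sigma_s$ are the critical points of $\theta$ on $\Sigma_s-A$, together with the $2n$ marked points $L\cap\Sigma_s$. None of them is near $A$. Call $s$ \emph{generic} if the critical points are nondegenerate and unmarked, and all special points lie in different pages.

Perturb $\theta$ slightly, away from $A$. This does not change the conjugacy class of $\beta$, and it keeps $a$ low and $b$ high. By Cerf theory~\cite{Cerf}, we may arrange that all but finitely many levels in $[a,b]$ are generic, including $a$ and $b$. We may also arrange that genericity fails at each remaining level in just one of two ways: there is one birth or death of a centre and a saddle, or exactly two special points lie in the same page. In the second case we call $s$ a \emph{double level}.

Each level has a finite cyclic sequence of states, separated by the pages that contain special points. Up to repetition of consecutive terms, this sequence can change only at a double level. Indeed, the state between a newly born centre and saddle agrees with one of its neighbours, because a centre does not affect the arcs. Just above a double level, the sequence is that of the double level with one state inserted between the two special points. The same holds just below it.

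\begin{definition}
A \emph{transition level} is a level in $(a,b)$ such that all levels just below it are low, and all levels just above it are high.
\end{definition}

By openness and \reflem{Thin}, a transition level is neither high nor low. Hence it is a double level, and all its states consist of essential arcs. Let $C_0$ and $C_1$ be its states just before and just after the page containing two special points. The state $C_+$ inserted between them at slightly higher levels is high. The state $C_-$ inserted at slightly lower levels is low.

\begin{lemma}\label{Lem:Dichotomy}
Either there is a transition level, or there are levels $s_-<s_+$ in $(a,b)$ such that levels just below $s_-$ are low, levels just above $s_+$ are high, and no level in $(s_-,s_+)$ is high or low.
\end{lemma}

\begin{proof}
The generic levels form finitely many intervals, and the sequence of states is constant on each. Let $s_-$ be the top of the last low interval. Let $s_+$ be the bottom of the first high interval after it. If $s_-=s_+$, this is a transition level. Otherwise the second alternative holds, by openness.
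\end{proof}

\subsection{Counting events}

Fix a generic level $s$, and let $t$ increase. An \emph{event} occurs when $D_t$ passes a special point. Centres do not affect the arcs, and neither do special points on components of $D_t\cap\Sigma_s$ that miss $A$. For the remaining events, the component containing the special point is one of the following:
\begin{itemize}
\item a \emph{cross}, that is, a saddle joined to four vertices;
\item a \emph{lasso}, that is, a saddle joined to two vertices and carrying one loop;
\item a \emph{marked arc}, that is, an arc joining two vertices through a marked point.
\end{itemize}
We say that the event \emph{involves} these vertices.

Suppose a circle of $D_t\cap\Sigma_s$ misses $L$ and bounds a disc $P$ in $\Sigma_s$. Computing its linking number with $L$ in two ways, we see that
\begin{equation}\label{Eqn:Linking}
\mbox{$\bdy P$ encloses at most $|P\cap L|$ marked points of $D_t$.}
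\end{equation}
In particular, a lasso whose loop bounds a disc in $\Sigma_s-L$ does not change the homotopy class of any arc. We call all other lassos, and all crosses and marked arcs, \emph{active}.

\begin{lemma}\label{Lem:Euler}
At a generic level, let $X$ be the number of crosses and $Y$ the number of other active events. Then $2X+Y\leq 4k+2n-4$. If $k=1$, then $X=0$, and the loops of the lassos bound disjoint discs in $\Sigma_s$ that miss the marked arcs.
\end{lemma}

\begin{proof}
The pages induce a singular foliation of $\Sigma_s$. Let $W$ be the union of the components of the sets $D_t\cap\Sigma_s$ that meet $A$, together with a thin collar of circle leaves along the loop of each lasso. Then $W$ is a compact planar surface, with one boundary circle for each lasso. Say it has $c$ components.

Cap each boundary circle by a disc with one centre, to obtain $c$ spheres. The vertices and the centres have index $1$, and the saddles have index $-1$. The new centres cancel the saddles of the lassos, so $2c=2k-X$.

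Let $P_1,\dots,P_r$ be the closures of the components of $\Sigma_s-W$. The graph dual to $\bdy W$ is a tree with $c+r$ vertices. Hence $\sum_i(|\bdy P_i|-1)=c-1$, and the $P_i$ that are not discs have at most $2(c-1)$ boundary circles in total. Every active lasso not belonging to one of these circles has a marked point in its disc $P_i$. Every marked arc has a marked point in $W$. Thus $Y\leq 2n+2(c-1)$, and
\[ 2X+Y\leq 4k+2n-2c-2\leq 4k+2n-4. \]
If $k=1$, then $2c=2-X$ forces $c=1$ and $X=0$, so every $P_i$ is a disc.
\end{proof}

Identify the pages $D_t$, for $t\in\RR$, with the marked disc $D$, continuously in $t$ and by a fixed map on $A$. For each vertex $v$, fix a lift $\tilde v\in\ell$, and let $x_v(t)$ be the position at $\tilde v$ of the arc of the state that ends at $v$. Then
\begin{equation}\label{Eqn:Monodromy}
x_v(t+2\pi)=h(x_v(t)),
\end{equation}
where $h$ is the monodromy. Note that $|\omega(h)|=|\omega(\beta)|$. The function $x_v$ changes only at active events involving $v$.

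At an active event, the subsurface $G=D_t\cap\{f\geq s\}$ gains or loses a band, or its boundary moves across a marked point. (Here we set $f=\pm1$ on the spines.) So up to isotopy, the new subsurface is contained in the old one or contains it. It follows that the new arcs can be drawn with interiors disjoint from all the old arcs. They leave every vertex on the upper side of the old arc if $G$ shrinks, and on the lower side if $G$ grows.

We call the event \emph{positive} or \emph{negative} at an involved vertex $v$ according to whether this side is the positive or the negative side at $v$. The upper side of an arc is the positive side at exactly one of its two ends. Hence each active event is positive at exactly half of the vertices it involves.

By \reflem{Order}(2), an event that is positive at $v$ does not decrease $x_v$. It increases $x_v$ by at most $1$ if the old and new arcs at $v$ are essential. The opposite statements hold for a negative event.

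\begin{proposition}\label{Prop:ManyVertices}
If $k\geq 2$, then $|\omega(\beta)|\leq n-1$.
\end{proposition}

\begin{proof}
We first find a generic level at which every state contains an essential arc, and at most one state contains an inessential arc.

In the second case of \reflem{Dichotomy}, any generic level in $(s_-,s_+)$ will do. Otherwise there is a transition level, and it suffices to show that $C_+$ or $C_-$ contains an essential arc. Suppose neither does. Each is obtained from $C_0$ by one event, and an event changes at most two arcs. Hence $k=2$, and both events are crosses.

The two essential arcs of $C_0$ cut $D$ into a middle region and two outer regions, and each outer region contains a marked point. The middle region meets $A$ in two segments $\delta$ and $\delta'$, which are both upper or both lower. A cross replaces the two arcs by two arcs in the middle region, one of which joins the ends of $\delta$. This arc separates $\delta$ from the outer regions. Since it is inessential, it bounds a disc with $\delta$ that has no marked points. Therefore $C_+$ and $C_-$ are both high or both low. As $C_+$ is high and $C_-$ is low, this contradicts \reflem{Thin}.

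Now work at the level we have found. Let $R_v$ be the number of active events that are positive at $v$ during one period. We claim that
\[ x_v(t+2\pi)\leq x_v(t)+R_v \]
whenever the state at $t$ consists of essential arcs. This is clear if the arc at $v$ is always essential. Suppose it is inessential in the exceptional state. That state contains an essential arc $\eta$, which does not end at $v$. The arcs at $v$ in the two neighbouring states can each be drawn with interior disjoint from $\eta$. By \reflem{Order}(3), the two events adjacent to the exceptional state together change $x_v$ by at most $1$. One of them is positive at $v$, since $x_v$ becomes infinite and then finite again. This proves the claim.

By \reflem{Euler}, $\sum_v R_v=2X+Y\leq 4k+2n-4$. There are $2k$ vertices, so one of them satisfies
\[ R_v\leq 2+\frac{n-2}{k}\leq 1+\frac n2\leq n-1. \]
Then $\omega(h)\leq n-1$ by \eqref{Eqn:Translation} and \eqref{Eqn:Monodromy}. Counting negative events in the same way gives $\omega(h)\geq-(n-1)$.
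\end{proof}

\subsection{The case of two vertices}

Suppose now that $k=1$. Here the count above would give $n$ at best, and we must compare different levels.

There are two vertices $v$ and $w$, an upper segment $\delta_+$ and a lower segment $\delta_-$. A state is a single arc $\gamma$. Label the vertices so that the upper side of $\gamma$ is the positive side at $v$, and orient $\gamma$ and $\delta_\pm$ from $v$ to $w$. Let $u(\gamma)$ be the number of marked points between $\gamma$ and $\delta_+$. The state is high exactly when $u=0$, and low exactly when $u=n$.

Call an event a \emph{descent} if it decreases $u$, and an \emph{ascent} if it increases $u$. Any other event preserves the isotopy class of the arc, since the old and new arcs then cobound a disc with no marked points. A descent moves the arc into its upper side. So it is positive at $v$ and negative at $w$, and the reverse holds for an ascent.

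The \emph{variation} $V(s)$ is the sum of the absolute changes in $u$ around the cyclic sequence of states at level $s$. A marked arc changes $u$ by one. A lasso changes $u$ by the number of marked points that its loop encloses in the page. So \eqref{Eqn:Linking} and \reflem{Euler} give
\begin{equation}\label{Eqn:Variation}
V(s)\leq 2n \quad\mbox{at every generic level $s$.}
\end{equation}

\begin{lemma}\label{Lem:Interval}
If $k=1$ and there is no transition level, then $|\omega(\beta)|\leq n-1$.
\end{lemma}

\begin{proof}
Suppose $|\omega(\beta)|>n-1$. Take $s_-<s_+$ as in \reflem{Dichotomy}, and consider a generic level between them. All its arcs are essential.

Group the descents into maximal runs not interrupted by an ascent, and let $d$ be the number of runs in one period. The arcs in a run are nested, so the first and last have disjoint interiors. By \reflem{Order}(2), an entire run increases $x_v$ by at most $1$, and decreases $x_w$ by at most $1$. Ascents do not increase $x_v$ or decrease $x_w$. Hence $|\omega(h)|\leq d$, and so $d\geq n$.

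By \eqref{Eqn:Variation}, there must be exactly $n$ descents and $n$ ascents, they alternate, and each changes $u$ by one. Thus $V=2n$, and $u$ takes exactly two values $j$ and $j+1$ at this level.

Now move to an adjacent non-generic level in $[s_-,s_+]$. Up to repetition, this deletes at most one state. So the variation there is at least $2n-2$, and both $j$ and $j+1$ still occur. These values then occur on the other side of that level as well. It follows that $j$ is the same for all generic levels in $(s_-,s_+)$.

Just above $s_+$, a state with $u=0$ is inserted between two states with $u\geq j$. This adds at least $2j$ to the variation. Then \eqref{Eqn:Variation} gives $2n-2+2j\leq 2n$, so $j\leq1$. Just below $s_-$, a state with $u=n$ is inserted between two states with $u\leq j+1$. The same argument gives $n-j-1\leq1$. Hence $n\leq3$, a contradiction.
\end{proof}

\begin{lemma}\label{Lem:Double}
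Suppose $k=1$ and there is a transition level. Let $\gamma_0$ and $\gamma_1$ be the arcs of the states $C_0$ and $C_1$. Then their positions at $\tilde v$ differ by at most $1$, and so do their positions at $\tilde w$.
\end{lemma}

\begin{proof}
By symmetry we need only consider $\tilde v$. Let $\gamma_\pm$ be the arc of $C_\pm$. Then $u(\gamma_+)=0$ and $u(\gamma_-)=n$, so $\gamma_\pm\simeq\delta_\pm$ as paths in $F$. On the other hand, $0<u(\gamma_i)<n$ for $i=0,1$. The lifts of $\delta_\pm$ starting at $\tilde v$ end at the two lifts $\tilde w_\pm$ of $w$ that are adjacent to $\tilde v$.

Let $p$ and $q$ be the two special points that lie in one page. This page meets the level sphere in a graph. Let $\Gamma$ be the component containing $v$ and $w$, and call its edges at $v$ and $w$ the \emph{legs}. We regard a marked point on $\Gamma$ as a node of valence two. Each node has two resolutions: a saddle can be smoothed in two ways, and a marked point can be passed on either side.

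The arcs $\gamma_0,\gamma_+,\gamma_1,\gamma_-$ come from resolutions of $\Gamma$. In this cyclic order, one passes from each to the next by the event at $p$ or the event at $q$, alternately. Every such step changes $u$. Therefore $p$ and $q$ both lie on $\Gamma$, the four arcs arise from the four resolutions, and each arc runs through both nodes.

The two legs cannot end at the same node. For the edges are oriented as the boundary of $G$, so that one leg would enter the node and the other would leave it. They would then be adjacent at the node, and one resolution would join them directly, missing the other node. So we may assume that the leg from $v$ ends at $p$, and the leg from $w$ ends at $q$. By parity, $p$ and $q$ are joined by one edge or by three.

\vspace{1mm}

\textbf{Case 1:} There is one edge. The two resolutions at $p$ give paths $P,P'$ from $v$ to the midpoint of this edge. Those at $q$ give paths $Q,Q'$ from the midpoint to $w$. Choose labels so that $\gamma_+=PQ$ and $\gamma_-=P'Q'$. Exchanging $\gamma_0$ and $\gamma_1$ if necessary, we have $\gamma_0=PQ'$ and
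\[ \gamma_1=P'Q\simeq(P'Q')(PQ')^{-1}(PQ)\simeq\delta_-\,\gamma_0^{-1}\,\delta_+. \]
Thus $x(\gamma_1,\tilde v)=x(\gamma_0,\tilde w_-)$. Since $\tilde v-1<\tilde w_-<\tilde v+1$, \reflem{Order}(1) shows that this is within $1$ of $x(\gamma_0,\tilde v)$.

\vspace{1mm}

\textbf{Case 2:} There are three edges. Together with the legs, they give paths $E_1,E_2,E_3$ from $v$ to $w$, numbered in order from $\delta_+$ to $\delta_-$. The four resolutions give arcs homotopic to
\[ E_1,\qquad E_3,\qquad E_1E_2^{-1}E_3,\qquad E_3E_2^{-1}E_1. \]
Among these, $u$ is least on $E_1$ and greatest on $E_3$. So $E_1\simeq\delta_+$ and $E_3\simeq\delta_-$, and $\gamma_0,\gamma_1$ are homotopic to $\delta_+E_2^{-1}\delta_-$ and $\delta_-E_2^{-1}\delta_+$ in some order. Their positions at $\tilde v$ are $x(E_2,\tilde w_+)$ and $x(E_2,\tilde w_-)$, which differ by exactly $1$.
\end{proof}

\begin{proposition}\label{Prop:TwoVertices}
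If $k=1$, then $|\omega(\beta)|\leq n-1$.
\end{proposition}

\begin{proof}
By \reflem{Interval}, we may assume there is a transition level. Let $V_0$ be the contribution to its variation of all steps other than the one from $\gamma_0$ to $\gamma_1$. Applying \eqref{Eqn:Variation} just above and just below the level gives
\[ V_0+u(\gamma_0)+u(\gamma_1)\leq 2n \quad\mbox{and}\quad V_0+2n-u(\gamma_0)-u(\gamma_1)\leq 2n. \]
Adding these, we get $V_0\leq n$. So the other steps include at most $\lfloor n/2\rfloor$ descents, or at most $\lfloor n/2\rfloor$ ascents. Each of these steps is a single event between essential arcs.

In the first case, by \reflem{Double}, over one period $x_v$ increases by at most $\lfloor n/2\rfloor+1$, and $x_w$ decreases by at most that amount. In the second case, the same holds with $v$ and $w$ exchanged. Either way, $|\omega(h)|\leq\lfloor n/2\rfloor+1\leq n-1$.
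\end{proof}

We now drop the standing assumption of this section.

\begin{theorem}\label{Thm:Bridge}
Let $n\geq 4$, and let $L$ be the closure of $\beta\in B_n$, where $|\omega(\beta)|>n-1$. Then every $n$-bridge sphere $\Sigma$ for $L$ is carried to $D_0\cup D_\pi$ by an isotopy of $S^3$ that preserves $L$.
\end{theorem}

\begin{proof}
By Propositions~\ref{Prop:ManyVertices} and~\ref{Prop:TwoVertices}, we may assume after an isotopy that $\Sigma$ contains $A$. Then $A$ cuts $\Sigma$ into two discs $P$ and $P'$. Orient each so that its boundary is $A$. Each has algebraic intersection number $n$ with $L$, and together they meet $L$ in $2n$ points. So each meets $L$ in exactly $n$ points, all positive. Since $\Sigma$ separates, the points of $P$ and $P'$ alternate along $L$.

In the exterior of $L\cup A$, the disc $P$ gives a connected surface with the same homology class and Euler characteristic as a fibre. It is therefore isotopic to a fibre, by Thurston~\cite{Thurston}, and the same holds for $P'$. So we may assume $P=D_0$.

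Cut the exterior along $D_0$. In the resulting product, $P'$ gives an incompressible surface with one boundary circle at the core of each vertical annulus. By Waldhausen~\cite[Proposition~3.1]{Waldhausen}, it is isotopic in the product to the fibre $D_\pi$. These isotopies extend over $S^3$, preserving $L$ and $A$.
\end{proof}

\section{Uniqueness with effective twist bounds}\label{Sec:Uniqueness}

By \refthm{Bridge}, a second axis can be placed on the same bridge sphere as the first. In this section we show that the two curves are then parallel. The reason is that discs on either side of the sphere twist only a bounded amount about $A$. For handlebodies, bounds of this kind appear in work of Masur and Schleimer~\cite{MasurSchleimer}. We need a small constant, so we give a direct proof.

Let $\Sigma=D_0\cup D_\pi$, and identify $D_0$ with $D$. Each of the two balls $B_\pm$ bounded by $\Sigma$ is a union of pages. So it is a copy of $D\times[0,1]$, with $\bdy D\times[0,1]$ collapsed to $A$, in which $L$ is vertical. The projection $B_\pm\to D$ restricts to a homeomorphism $\phi_\pm\colon D_\pi\to D$ fixing $A$. The composition $h=\phi_+\phi_-^{-1}$ is the monodromy or its inverse.

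A \emph{shadow} for $B_\pm$ is an arc $e\subset\Sigma$ that, together with a strand of $L\cap B_\pm$, bounds a disc in $B_\pm$ meeting $L$ only in that strand. One end of $e$ lies in $D_0$ and the other in $D_\pi$, so $e$ crosses $A$.

Suppose $e$ meets $A$ minimally in the marked sphere $\Sigma$. Then $A$ cuts $e$ into essential arcs of $D_0$ and $D_\pi$. Given a lift $\tilde z\in\ell$ of a point of $e\cap A$, let $x(\tilde z)$ be the position at $\tilde z$ of the adjacent arc in $D_0$. Let $y(\tilde z)$ be the position at $\tilde z$ of the image under $\phi_\pm$ of the adjacent arc in $D_\pi$.

\begin{lemma}\label{Lem:Shadow}
For any such shadow, there are $\tilde z$ and $\tilde z'$ with $y(\tilde z)\leq x(\tilde z)$ and $x(\tilde z')\leq y(\tilde z')$.
\end{lemma}

\begin{proof}
Project $e$ to $D$. The projection of the disc bounded by $e$ and its strand gives a homotopy of this path, in $F$, into a small neighbourhood of a marked point. So a lift of the path to $\widetilde F$ starts and ends at the same cusp. It visits cusps $c_0,c_1,\dots,c_r,c_{r+1}=c_0$, where $c_1,\dots,c_r$ correspond to the $r\geq 1$ points of $e\cap A$. Consecutive cusps are distinct.

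A deck transformation taking $c_i$ to $\infty$ takes $c_{i-1}$ and $c_{i+1}$ to the numbers $x$ and $y$ at the $i$-th point. Which of the two cusps goes to $x$ alternates with $i$, because the arcs of $e$ lie alternately in $D_0$ and $D_\pi$.

Suppose that $y>x$ at every point, or that $y<x$ at every point. Then the triples $(c_{i-1},c_i,c_{i+1})$ consist of distinct points of the circle, and their cyclic orientations alternate. This means that the pair $\{c_i,c_{i+1}\}$ separates $c_{i-1}$ from $c_{i+2}$, for $1\leq i\leq r-1$.

For $0\leq i\leq r-1$, let $H_i$ be the open interval of the circle with endpoints $c_i$ and $c_{i+1}$ that contains $c_{i+2}$. Then $H_{i+1}$ does not contain $c_i$, so $H_{i+1}\subset H_i$. Thus $c_0=c_{r+1}$ lies in $H_{r-1}\subset H_0$. But $c_0$ is an endpoint of $H_0$, which is a contradiction.
\end{proof}

\begin{proposition}\label{Prop:TwoAxes}
Suppose $L$ is also a closed $n$-braid about an axis $A'$, and $\Sigma=D_0\cup D_\pi$ is also the union of two pages for $A'$. If $|\omega(\beta)|>3$, then $A'$ is isotopic to $A$ in $\Sigma-L$.
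\end{proposition}

\begin{proof}
Each of $A$ and $A'$ has $n$ marked points on either side in $\Sigma$. So if they can be made disjoint, they are parallel. Suppose they cannot.

Each ball $B_\pm$ is also a collapsed product of pages for $A'$. In this product, the vertical disc over an arc from a marked point to $A'$ gives a shadow $e_\pm$ that meets $A'$ once. Using geodesics for a hyperbolic metric on $\Sigma-L$ and a small perturbation, arrange that $A$, $A'$ and $e_\pm$ meet minimally in pairs, with no triple points. Then $|e_\pm\cap A'|\leq 1$, and $N=|A\cap A'|\geq 2$.

List the lifts to $\ell$ of the points of $A\cap A'$ in increasing order as $q_i$, for $i\in\ZZ$. Let $x_i$ be the position at $q_i$ of the adjacent arc of $A'\cap D_0$. Let $y_i^\pm$ be the position at $q_i$ of the image under $\phi_\pm$ of the adjacent arc of $A'\cap D_\pi$. All these arcs are essential. By \reflem{Order}(1), the three sequences are non-decreasing. Moreover, $y^\pm_{i+N}=y^\pm_i+1$ and $y_i^+=h(y_i^-)$.

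We claim that for each choice of sign, there are indices $i$ and $j$ with
\begin{equation}\label{Eqn:Compare}
y_i^\pm\leq x_{i+2} \quad\mbox{and}\quad x_j\leq y^\pm_{j+2}.
\end{equation}
Apply \reflem{Shadow} to $e_\pm$ to find $\tilde z$ with $y(\tilde z)\leq x(\tilde z)$, say with $q_m<\tilde z<q_{m+1}$. Of the two arcs of $e_\pm$ adjacent to this point, one misses $A'$ and the other meets $A'$ at most once.

Suppose the arc in $D_\pi$ misses $A'$. Then $y^\pm_m\leq y(\tilde z)$ by \reflem{Order}(1). The lift at $\tilde z$ of the arc in $D_0$ misses at least one of the lifts of arcs of $A'\cap D_0$ at $q_{m+1}$ and $q_{m+2}$. So $x(\tilde z)\leq x_{m+2}$, and we take $i=m$. If instead the arc in $D_0$ misses $A'$, the same reasoning gives $y^\pm_{m-1}\leq y(\tilde z)\leq x(\tilde z)\leq x_{m+1}$, and we take $i=m-1$. The second inequality of \eqref{Eqn:Compare} is obtained in the same way from $\tilde z'$.

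Now choose $i$ with $y_i^+\leq x_{i+2}$, and $j$ with $x_j\leq y_{j+2}^-$. We may change $j$ by a multiple of $N$, so assume $i+2\leq j\leq i+N+1$. Since $N\geq2$, we have $j+2\leq i+3N$. Therefore
\[ h(y_i^-)=y_i^+\leq x_j\leq y^-_{j+2}\leq y_i^-+3, \]
and $\omega(h)\leq 3$ by \eqref{Eqn:Translation}. Exchanging the signs gives $\omega(h^{-1})\leq 3$. This contradicts $|\omega(\beta)|>3$.
\end{proof}

\begin{theorem}\label{Thm:Unique}
Let $n\geq 3$, and let $L$ be the closure of $\beta\in B_n$ with axis $A$, where $|\omega(\beta)|>n-1$. Then every $n$-braid with closure isotopic to $L$ is conjugate to $\beta$. If $n\geq 4$, every axis $A'$ about which $L$ is a closed $n$-braid is isotopic to $A$ in $S^3-L$.
\end{theorem}

\begin{proof}
For $n=3$ this is \refcor{Three}, so let $n\geq 4$. Two pages for $A'$ form an $n$-bridge sphere. By \refthm{Bridge}, an isotopy preserving $L$ carries this sphere to $D_0\cup D_\pi$. Since $|\omega(\beta)|>n-1\geq 3$, \refprop{TwoAxes} shows that $A'$ is isotopic to $A$ in $S^3-L$. The isotopy respects the orientations of the axes, as both have linking number $n$ with $L$.

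Any $n$-braid with closure isotopic to $L$ provides such an axis $A'$. The parent links $L\cup A$ and $L\cup A'$ are then isotopic, so the braids are conjugate.
\end{proof}

Theorems~\ref{Thm:Bridge} and~\ref{Thm:Unique} together give \refthm{MainGeometric} and the first part of \refthm{Main}. We record three consequences, all for $n\geq3$.

\begin{corollary}
If $\beta\in B_n$ and $|\omega(\beta)|>n-1$, then the closure of $\beta$ is invertible if and only if $\beta$ is conjugate to the braid obtained by reading its word backwards.
\end{corollary}

\begin{proof}
The closure of the reversed word is the same link with the orientation of every component reversed. Apply \refthm{Unique}.
\end{proof}

Adding full twists is Dehn filling on the axis. So the next result bounds the number of these fillings that can identify two different parent links.

\begin{corollary}
If $\alpha,\beta\in B_n$ are not conjugate, then $\Delta^{2m}\alpha$ and $\Delta^{2m}\beta$ have isotopic closures for at most $2n-1$ integers $m$.
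\end{corollary}

\begin{proof}
The two braids are never conjugate, because $\Delta^2$ is central. So if their closures are isotopic, then $|\omega(\beta)+m|\leq n-1$.
\end{proof}

The last consequence covers T-links~\cite{BirmanKofman} with a long final torus braid. It also allows the other torus braids to be twisted in either direction.

\begin{corollary}
Let $2\leq r_1<\dots<r_j<n$, let $s_1,\dots,s_j$ be any integers, and let $q\geq n^2$. Then, up to conjugacy,
\[ \beta=(\sigma_1\dots\sigma_{r_1-1})^{s_1}\dots(\sigma_1\dots\sigma_{r_j-1})^{s_j}(\sigma_1\dots\sigma_{n-1})^q \]
is the only $n$-braid representing its closure.
\end{corollary}

\begin{proof}
The first $j$ factors fix an arc from $\bdy D$ to the last marked point. Let $x$ be its position. The last factor is $\Delta^{2n}$ times a positive word, so $\beta(x)\geq x+n$. Hence $\omega(\beta)\geq n$.
\end{proof}

\section{Non-conjugate braids obtained by half-twists}\label{Sec:Examples}

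In this section we show that the bound $n-1$ cannot be lowered. For $n=3$, the examples are flypes, as in~\cite{BM3}. For $n\geq4$, we start with a link that is braided symmetrically about both components of a Hopf link, and break the symmetry with two half-twists. The construction was suggested by the non-minimal braids of Malyutin and Netsvetaev~\cite[Example~7.5]{MN}; see also~\cite{FellerHubbard}.

\begin{lemma}\label{Lem:ExampleThree}
There are non-conjugate braids $\beta,\beta'\in B_3$ with isotopic closures, such that $\beta\succ\Delta^4$ and $\beta'\succ\Delta^4$.
\end{lemma}

\begin{proof}
Let $\beta_{a,b,c}=\Delta^4\sigma_1^a\sigma_2^{-1}\sigma_1^b\sigma_2^{-1}\sigma_1^c\sigma_2^{-1}$. Substituting $\sigma_2^{-1}=\sigma_1\Delta^{-1}\sigma_1$, where $\Delta=\sigma_1\sigma_2\sigma_1$, shows that this braid is conjugate to $\sigma_1^{a+3}\sigma_2^{b+2}\sigma_1^{c+3}\sigma_2$. Up to conjugacy, a flype exchanges the two powers of $\sigma_1$ in this word. So $\beta=\beta_{0,1,2}$ and $\beta'=\beta_{2,1,0}$ have isotopic closures.

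Both braids exceed $\Delta^4$, since the words following $\Delta^4$ contain $\sigma_1$ but not $\sigma_1^{-1}$. Two positive words in $\sigma_1$ and $\sigma_2^{-1}$ that contain both letters are conjugate in $B_3/\langle\Delta^2\rangle\cong\mathrm{PSL}_2(\ZZ)$ only if they are cyclic permutations of each other. Our two words are not.
\end{proof}

\begin{lemma}\label{Lem:ExampleGeneral}
For $n\geq 4$, there are non-conjugate braids $\beta,\beta'\in B_n$ with isotopic closures, such that $\beta\succ\Delta^{2n-2}$ and $\omega(\beta')\geq n-1$.
\end{lemma}

\begin{proof}
Let $A\cup A'$ be a Hopf link, and write its complement as $(\RR^2/\ZZ^2)\times(0,1)$, with $A$ at height $0$ and $A'$ at height $1$. The pages for $A$ are the level sets of the first coordinate, and the pages for $A'$ are the level sets of the second. Put $q=n-1$ and $N=q^2-1$. Let $K$ be the curve $t\mapsto t(1,q)$ at height $1/3$, and let $K'$ be the curve $t\mapsto t(q,1)$ at height $2/3$, for $t\in\RR/\ZZ$.

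The link $K\cup K'$ is a closed $n$-braid about both axes. In the braid $\beta_0$ about $A$, the curve $K$ is a single outermost strand that encircles all the others $q$ times. Orient $S^3$ so that this twisting is right-handed. Let $x$ be the position of the radial arc from $A$ to $K$ in a page. Then $\beta_0(x)=x+q$. Exchanging the first two coordinates and reversing the third preserves the orientation of $S^3$, and swaps $(A,K)$ with $(A',K')$. So the same statement holds for the braid about $A'$.

The projections of $K$ and $K'$ to the torus cross at the points
\[ p_0=(0,0) \quad\mbox{and}\quad p_1=\tfrac1N(1,q)\equiv\tfrac qN(q,1). \]
Each segment $\{p_i\}\times[1/3,2/3]$ joins $K$ to $K'$, and lies in a page for $A$ and in a page for $A'$. Near each segment, bend the two strands to run in the direction $(1,1)$. Then insert a right-handed half-twist that exchanges them along the segment, keeping their projections to the torus nearly parallel to $(1,1)$. The resulting link $L$ is still a closed $n$-braid about both axes. Let $\beta$ and $\beta'$ be the braids about $A$ and $A'$.

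Each of these braids is obtained from the earlier one by inserting two conjugates of $\sigma_1$. Hence $\beta(x)\geq x+q$, and likewise $\omega(\beta')\geq q$.

The link $L$ has two components. One follows $K$ from $p_0$ to $p_1$, and then $K'$ from $p_1$ to $p_0$. Its homology class on the torus is
\[ \tfrac1N(1,q)+\left(1-\tfrac qN\right)(q,1)=(n-2,1). \]
The other component has class $(n,n)-(n-2,1)=(2,n-1)$. So the permutation of $\beta$ has cycles of lengths $n-2$ and $2$, while that of $\beta'$ has cycles of lengths $1$ and $n-1$. As $n\geq4$, the braids are not conjugate.

Finally, $\beta$ fixes no marked point, so $\beta(x)\neq x+q$. Thus $\Delta^{-2q}\beta$ moves the radial arc strictly in the positive direction. Conjugate $\beta$ so that this arc becomes the standard arc from $\bdy D$ to the first marked point. The description of Dehornoy's order by curve diagrams~\cite{FGRRW} then gives $\beta\succ\Delta^{2q}$.
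\end{proof}

\begin{theorem}\label{Thm:Sharp}
For every $n\geq 3$, there are non-conjugate braids $\beta,\beta'\in B_n$ with isotopic closures and with $\omega(\beta)=\omega(\beta')=[\beta]_D=n-1$.
\end{theorem}

\begin{proof}
Take the braids of \reflem{ExampleThree} or \reflem{ExampleGeneral}. By those lemmas and \eqref{Eqn:Floor}, all three numbers are at least $n-1$. By \refthm{Unique} and \eqref{Eqn:Floor}, all three are at most $n-1$.
\end{proof}

This completes the proof of \refthm{Main}. It also shows that $r(n)\geq n-1$. Conversely, if $[\beta]_D>n-1$, then $|\omega(\beta)|\geq n$ by \eqref{Eqn:Floor}, and \refthm{Unique} applies. So $r(n)=n-1$, which is \refcor{Floor}.

\begin{thebibliography}{99}

\bibitem{Alexander} J.~W. Alexander, \emph{A lemma on systems of knotted curves}, Proc. Nat. Acad. Sci. USA \textbf{9} (1923), 93--95.

\bibitem{BS} D.~Bachman and S.~Schleimer, \emph{Surface bundles versus Heegaard splittings}, Comm. Anal. Geom. \textbf{13} (2005), 903--928.

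\bibitem{BirmanKofman} J.~S. Birman and I.~Kofman, \emph{A new twist on Lorenz links}, J. Topol. \textbf{2} (2009), 227--248.

\bibitem{BM3} J.~S. Birman and W.~W. Menasco, \emph{Studying links via closed braids. III. Classifying links which are closed $3$-braids}, Pacific J. Math. \textbf{161} (1993), 25--113.

\bibitem{MTWS} J.~S. Birman and W.~W. Menasco, \emph{Stabilization in the braid groups. I. MTWS}, Geom. Topol. \textbf{10} (2006), 413--540.

\bibitem{Cengiz} M.~Cengiz, \emph{Heegaard genus and complexity of fibered knots}, arXiv:1912.13019.

\bibitem{Cerf} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{39} (1970), 5--173.

\bibitem{dPP} T.~de~Paiva and J.~S. Purcell, \emph{Hyperbolic and satellite Lorenz links obtained by twisting}, arXiv:2301.01934.

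\bibitem{Dehornoy} P.~Dehornoy, \emph{Braid ordering: history and connections with knots}, lecture slides, ILDT conference, Kyoto, 2015.

\bibitem{FellerHubbard} P.~Feller and D.~Hubbard, \emph{Braids with as many full twists as strands realize the braid index}, J. Topol. \textbf{12} (2019), 1069--1092.

\bibitem{FGRRW} R.~Fenn, M.~T. Greene, D.~Rolfsen, C.~Rourke, and B.~Wiest, \emph{Ordering the braid groups}, Pacific J. Math. \textbf{191} (1999), 49--74.

\bibitem{Gabai} D.~Gabai, \emph{Foliations and the topology of $3$-manifolds. III}, J. Differential Geom. \textbf{26} (1987), 479--536.

\bibitem{Garside} F.~A. Garside, \emph{The braid group and other groups}, Quart. J. Math. Oxford Ser. (2) \textbf{20} (1969), 235--254.

\bibitem{Ito} T.~Ito, \emph{Braid ordering and the geometry of closed braid}, Geom. Topol. \textbf{15} (2011), 473--498. For $r(n)$, see Section~2 of the version at arXiv:0805.1447.

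\bibitem{IK} T.~Ito and K.~Kawamuro, \emph{Essential open book foliations and fractional Dehn twist coefficient}, Geom. Dedicata \textbf{187} (2017), 17--67.

\bibitem{Johnson} J.~Johnson, \emph{Heegaard splittings and open books}, arXiv:1110.2142.

\bibitem{Malyutin} A.~V. Malyutin, \emph{Twist number of (closed) braids}, St. Petersburg Math. J. \textbf{16} (2005), 791--813.

\bibitem{MN} A.~V. Malyutin and N.~Yu. Netsvetaev, \emph{Dehornoy's ordering on the braid group and braid moves}, St. Petersburg Math. J. \textbf{15} (2004), 437--448.

\bibitem{MasurSchleimer} H.~Masur and S.~Schleimer, \emph{The geometry of the disk complex}, J. Amer. Math. Soc. \textbf{26} (2013), 1--62.

\bibitem{Morton} H.~R. Morton, \emph{Infinitely many fibred knots having the same Alexander polynomial}, Topology \textbf{17} (1978), 101--104.

\bibitem{MurasugiThomas} K.~Murasugi and R.~S.~D. Thomas, \emph{Isotopic closed nonconjugate braids}, Proc. Amer. Math. Soc. \textbf{33} (1972), 137--139.

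\bibitem{Rieck} Y.~Rieck, \emph{Heegaard structures of manifolds in the Dehn filling space}, Topology \textbf{39} (2000), 619--641.

\bibitem{RS} H.~Rubinstein and M.~Scharlemann, \emph{Comparing Heegaard splittings of non-Haken $3$-manifolds}, Topology \textbf{35} (1996), 1005--1026.

\bibitem{ShinjoStoimenow} R.~Shinjo and A.~Stoimenow, \emph{Exchange moves and braid representations of links}, arXiv:1103.2510.

\bibitem{ShortWiest} H.~Short and B.~Wiest, \emph{Orderings of mapping class groups after Thurston}, Enseign. Math. (2) \textbf{46} (2000), 279--312.

\bibitem{Thurston} W.~P. Thurston, \emph{A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no.~339, 99--130.

\bibitem{Waldhausen} F.~Waldhausen, \emph{On irreducible $3$-manifolds which are sufficiently large}, Ann. of Math. (2) \textbf{87} (1968), 56--88.

\end{thebibliography}

\end{document}
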